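\documentclass[leqno,10pt]{article}
\usepackage{amssymb,amsmath}

\newenvironment{proof}{{\bf Proof. }}{\hfill$\Box$\par\bigskip}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exam}[theo]{Example}

\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Nbb}{\mathbb{N}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\e}{\operatorname{e}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\jt}{\langle\tau\rangle}
\newcommand{\jn}{\langle\nu\rangle}
\newcommand{\eps}{\varepsilon}

\title{Eigenvalues of transversally elliptic operators}
\author{Claude}
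\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

{\small\tableofcontents}

\section{Introduction}

Let $M$ be a closed manifold of dimension $n$, and let $P$ be a positive elliptic operator of order $m$ on $M$, with scalar principal symbol $p$. By a theorem of H\"ormander \cite{Hormander}, the number of eigenvalues of $P$ below $\lambda^m$ is
\begin{equation}\label{eq:hormander}
N(\lambda)=(2\pi)^{-n}\vol\{p\leq 1\}\,\lambda^n+O(\lambda^{n-1}).
\end{equation}
The round sphere shows that the remainder is optimal. Ivrii extended this estimate to systems \cite{Ivrii-book}. When the closed bicharacteristics have measure zero, there is a second term \cite{DG,Ivrii80}. The purpose of this article is to prove these results on the orbit space of an {\bf arbitrary} action of a compact Lie group.

Let $K$ be a compact Lie group acting on $M$, and suppose that $M/K$ is connected, of dimension $d\geq 1$. Let $\T^*_KM$ be the set of covectors orthogonal to the orbits. An invariant operator $D$ is transversally elliptic when its symbol is invertible on $\T^*_KM\setminus 0$. Atiyah and Singer showed that every irreducible representation $\tau$ of $K$ then has finite multiplicity in $\ker D$ and in $\ker D^*$ \cite{Atiyah}. The resulting index is computed by the formulae of Berline--Vergne \cite{BV} and Paradan--Vergne \cite{PV}. The multiplicity of $\tau$ in the index is the difference between the numbers of eigenvalues of type $\tau$ of $D^*D$ and of $DD^*$. We study each of these two numbers separately.

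The difficulty is that $\T^*_KM$ is singular. In \cite{PV} the integrand is a closed form, so it can be multiplied by a form cohomologous to $1$ and the singularities never have to be examined. A counting function offers no such freedom.

Let $\Ecal$ be a $K$-equivariant Hermitian vector bundle on $M$. Throughout, $P$ is an invariant, formally self-adjoint, classical pseudo-differential operator of order $m\geq 1$ on $\Ecal$, whose principal symbol $p$ is {\bf positive definite on $\T^*_KM\setminus 0$}. For example, $P=D^*D$. The operator $P$ has discrete spectrum on the multiplicity space
$$
\Hcal_\tau=\Hom_K(V_\tau,L^2(M,\Ecal)),\qquad \tau\in\hat K.
$$
Let $N_\tau(\lambda)$ be the number of its eigenvalues on $\Hcal_\tau$ which are at most $\lambda^m$.

Let $M_0$ be the union of the principal orbits and let $B=M_0/K$. The spaces $\Hom_{K_x}(V_\tau,\Ecal_x)$, $x\in M_0$, form a vector bundle $\Ecal_\tau$ on $B$, of rank $r_\tau$. The symbol $p$ induces an endomorphism $p_\tau$ of $\Ecal_\tau$ over $\T^*B=(\T^*_KM_0)/K$. We set
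$$
a_\tau=(2\pi)^{-d}\int_{\T^*B}\#\{\hbox{eigenvalues of $p_\tau(x,\xi)$ which are}\leq 1\}\,dx\,d\xi .
$$
The ratio $a_\tau/r_\tau$ stays between two positive constants. Finally, $\jt^2-1$ denotes the value of the Casimir operator on $V_\tau$.

\begin{theo}\label{theo:weyl}
{\rm (a)} For every $\tau\in\hat K$,
$$
N_\tau(\lambda)=a_\tau\lambda^d+O(\lambda^{d-1}).
$$
{\rm (b)} If $K$ is connected, then for every $\eps>0$ there is a constant $C$ such that, for all $\tau\in\hat K$ and all $\lambda\geq\jt$,
$$
\big|N_\tau(\lambda)-a_\tau\lambda^d\big|\leq C\,r_\tau\,\jt^{1+\eps}\,\lambda^{d-1}.
$$
\end{theo}

No hypothesis is made on the orbit types or on the multiplicities of the eigenvalues of $p$. The exponent of $\lambda$ is optimal, and the exponent of $\jt$ cannot be taken less than $1$ (Example \ref{ex:sphere}). In particular the Weyl law holds simultaneously for all representations with $\jt\leq\lambda^{1-\eps}$.

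To state the second term we need to describe the boundary $\partial B$ of $M/K$, the union of the strata of dimension $d-1$. At a point $x$ above $\partial B$, the normal space to the orbit is $\Rbb^{d-1}\oplus\Rbb^{k+1}$. The group $K_x$ acts trivially on the first factor and transitively on the unit sphere of the second. Let $\mathcal{Y}_l$ be the space of homogeneous harmonic polynomials of degree $l$ on $\Rbb^{k+1}$, and set
$$
\beta_\tau(x)=\sum_{l\geq 0}\Big(l+\frac{k-1}{2}\Big)\dim\Hom_{K_x}(V_\tau,\Ecal_x\otimes\mathcal{Y}_l).
$$
The sum is finite, since by Frobenius reciprocity these dimensions add up to $r_\tau$.

\begin{theo}\label{theo:second}
Suppose that $d\geq 2$ and that $p$ is scalar, with Hamiltonian flow $\Phi_t$. Suppose that the points $z\in\T^*_KM_0$ such that $\Phi_t(z)\in K\cdot z$ for some $t\neq 0$ form a set of measure zero. Then there is a number $b_\tau$ such that
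$$
N_\tau(\lambda)=a_\tau\lambda^d+b_\tau\lambda^{d-1}+o(\lambda^{d-1}).
$$
If $P$ is a differential operator with $p=|\xi|^2$ for a Riemannian metric on $M$, then
$$
b_\tau=-\frac{\omega_{d-1}}{2\,(2\pi)^{d-1}}\int_{\partial B}\beta_\tau\,d\!\vol ,
$$
where $\omega_{d-1}$ is the volume of the unit ball of $\Rbb^{d-1}$.
\end{theo}

When $\Zbb/2\Zbb$ acts on the double of a manifold with totally geodesic boundary, we have $\beta_\tau=\pm\frac12$, and we recover Weyl's term for the Dirichlet and Neumann problems.

\begin{theo}\label{theo:heat}
If $P$ is a differential operator, then as $t\to 0^+$ the trace of $\e^{-tP}$ on $\Hcal_\tau$ has an asymptotic expansion
$\sum_{j\geq 0}\alpha_j(\tau)\,t^{(j-d)/m}$. There are {\bf no logarithmic terms}.
\end{theo}

Let us recall what was known. For elliptic operators, the leading term $a_\tau\lambda^d$ was found by Donnelly \cite{Donnelly} and Br\"uning--Heintze \cite{BH79}. Remainder estimates were then obtained for finite groups, and under regularity hypotheses on the action or on the moment map \cite{Bruning,HR,GU}. For general actions, the best result we know is that of Ramacher \cite{Ramacher}. Using a resolution of singularities, he obtains the remainder $O(\lambda^{d-1}(\log\lambda)^\Lambda)$ for scalar elliptic operators, with $\Lambda$ depending on the chains of isotropy types. In \cite{Ramacher2} he allows $\tau$ to grow like a small power of $\lambda$. Br\"uning and Heintze \cite{BH84} proved that the equivariant heat trace has an expansion in the functions $t^{j/2}(\log t)^k$. Whether the logarithms ever occur was left open there, and again in Richardson's work on Riemannian foliations \cite{Richardson10}. For circle actions, complete expansions of the underlying oscillatory integrals are due to Delarue and Ramacher \cite{DR}.

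Our proof uses no resolution of singularities, and has three steps. First, when $K$ is a torus, we compute traces in a basis of Hermite functions on a slice. A trace then becomes a Riemann sum over the lattice points of a rational polyhedron, and such a sum has an Euler--Maclaurin expansion in integer powers (compare \cite{GS,BV-EM}).

Second, we pass to a general group by the Weyl character formula, as is done for the index in \cite{Atiyah,Vergne}. This gives an expansion which appears to start at too high an order, with constants that grow too fast in $\tau$. An upper bound coming from Kato's inequality corrects both defects. The outcome is Theorem \ref{theo:trace}.

Third, we show that the wave trace is negligible at small non-zero times. The method is Ivrii's \cite{Ivrii-book}, in a form close to the minimal velocity estimates of \cite{HSS}. It applies on singular quotients because the dilation towards an orbit gives an {\em invariant} escape function.

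We do not know how to remove $\eps$ from Theorem \ref{theo:weyl}(b), and we do not obtain asymptotics when $\jt$ is comparable to $\lambda$.

\begin{exam}\label{ex:sphere}
Let the circle rotate the sphere $S^2$, and let $P$ be the Laplacian. Here $d=1$. In weight $\nu\in\Zbb$ the eigenvalues are the $l(l+1)$ with $l\geq|\nu|$. Thus
$$
N_\nu(\lambda)=\lambda-|\nu|+O(1),\qquad \lambda\geq|\nu|.
$$
The term $-|\nu|$ comes from the two poles, at each of which $\beta_\nu=|\nu|$.

Near a pole, the action is the rotation of $\Rbb^2$. There is a basis of Hermite functions $e_k$, $k\in\Nbb^2$, with $e_k$ of weight $k_1-k_2$. The diagonal entries of a semi-classical operator in this basis have the form $b(hk)$, with $b$ smooth. For $\nu\geq 0$, its trace in weight $\nu$ is therefore
\begin{align*}
\sum_{l\geq 0}b(hl+h\nu,hl)={}&\frac1h\int_0^\infty b(y,y)\,dy+\frac12\, b(0,0)\\
&+\nu\int_0^\infty\partial_1b(y,y)\,dy+O\big(h(1+\nu^2)\big).
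\end{align*}
The singular point of the reduced space has become the end point of a half-line.
\end{exam}

\section{The counting function}

\subsection{Multiplicity spaces}

We fix an invariant Riemannian metric on $M$ and an invariant Hermitian connection $\nabla$ on $\Ecal$, and we write $\Delta=\nabla^*\nabla$. After conjugating by a positive invariant function, we may suppose that $L^2(M,\Ecal)$ is defined by the Riemannian density.

We identify $\Hcal_\tau$ with $L^2(M,\Ecal\otimes V_\tau^*)^K$. It is zero when $r_\tau=0$, so we assume $r_\tau\geq 1$. For an invariant operator $A$, we denote by $\Tr_\tau A$, $\|A\|_{1,\tau}$ and $\|A\|_{2,\tau}$ its trace, trace norm and Hilbert--Schmidt norm on $\Hcal_\tau$. These norms are at most the corresponding norms on $L^2(M,\Ecal)$.

Let $\Omega\geq 0$ be the Casimir operator of $K$, acting on sections of $\Ecal$. It is a second order operator, and its principal symbol is scalar and vanishes exactly on $\T^*_KM$. It acts on $\Hcal_\tau$ by $\jt^2-1$.

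\begin{rem}
Our constants are independent of $\tau$ when $K$ is connected. When $K$ is not connected, $\tau$ is fixed and they may depend on it.
\end{rem}

\subsection{Symbols and pseudo-differential operators}\label{subsec:symbols}

We use the semi-classical calculus \cite{DS,Zworski}, with parameter $h\in(0,1]$. A quantity is {\em negligible} if it is $O(h^N)$ for all $N$.

Let $\Psi$ be the space of $K$-invariant semi-classical operators on $\Ecal$ whose local symbols are Schwartz in $\xi$ and have an expansion $\sum_j h^ja_j$. It has a Fr\'echet topology, given by the seminorms of the $a_j$ and of the remainders. Let $\Psi_0\subset\Psi$ consist of the operators whose microsupport is compact and does not meet the zero section. Averaging over $K$ gives microlocal partitions of unity in $\Psi_0$, subordinate to any cover by invariant open sets.

The following facts are standard. The operator $Q$ is invariant and independent of $h$.
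\begin{itemize}
\item If $Q$ is classical of order $k$ and $A\in\Psi_0$, then $h^kQA$ and $h^kAQ$ belong to $\Psi_0$.
\item Let $Q$ be positive and elliptic of order one, with principal symbol $q$. If $f\in C_c^\infty(\Rbb)$ is constant near $0$, then $f(hQ)\in\Psi$, with principal symbol $f(q)$. The map $f\mapsto f(hQ)$ sends $C_c^\infty(0,\infty)$ continuously into $\Psi_0$.
\item If $Q$ is a self-adjoint differential operator of order $m$ with positive definite principal symbol, then $\e^{-h^mQ}\in\Psi$. Its full symbol depends locally and continuously on $Q$.
\end{itemize}

\begin{lem}\label{lem:conormal}
If the microsupport of $A\in\Psi_0$ does not meet $\T^*_KM$, then $\|A\|_{1,\tau}$ is negligible, uniformly for $\jt\leq h^{-1+\delta}$, for any $\delta>0$.
\end{lem}

\begin{proof}
The operator $h^2\Omega$ is elliptic on the microsupport of $A$. So, up to a negligible operator, $A=A_N(h^2\Omega)^N$ with $A_N\in\Psi_0$. This gives the bound $C h^{-n}(h\jt)^{2N}$.
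\end{proof}

\subsection{An upper bound}

Let $\Delta_0$ be the Laplacian on functions, and let $\Tr_1$ denote the trace on invariant functions. We use the theorem of Donnelly and Br\"uning--Heintze \cite{Donnelly,BH79} in the following form: $\vol(B)$ is finite, and
\begin{equation}\label{eq:DBH}
\lim_{t\to 0}\ (4\pi t)^{d/2}\Tr_1\e^{-t\Delta_0}=\vol(B).
\end{equation}

\begin{prop}\label{prop:bound}
Let $A\in\Psi$, with principal symbol $\sigma$. Then
$$
\|A\|_{1,\tau}\leq C\,r_\tau\,h^{-d},\qquad
\lim_{h\to 0}h^d\Tr_\tau A=(2\pi)^{-d}\int_{\T^*B}\tr\sigma_\tau ,
$$
where $\sigma_\tau$ is the induced endomorphism of $\Ecal_\tau$, and $C$ is a continuous seminorm of $A$.
\end{prop}

\begin{proof}
Let $k_t$ and $k_t^0$ be the heat kernels of $\Delta$ and $\Delta_0$. Kato's inequality gives $|k_t(x,y)|\leq k^0_t(x,y)$ \cite{HSU}. Compose $\e^{-t\Delta}$ with the projection of $L^2(M,\Ecal\otimes V_\tau^*)$ onto $\Hcal_\tau$. The kernel of the composite at $(x,x)$ has norm at most $\int_Kk^0_t(x,gx)\,dg$, and its range consists of $K_x$-fixed vectors. So its rank is at most $r_\tau$ for $x\in M_0$. Since $M_0$ has full measure,
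\begin{equation}\label{eq:kato}
\Tr_\tau(\chi\e^{-t\Delta})\leq r_\tau\Tr_1(\chi\e^{-t\Delta_0})
\end{equation}
for every invariant function $\chi\geq 0$.

Let $R=(1+h^2\Delta)^{-n}$. Then $R^2$ is a constant multiple of $\int_0^\infty s^{2n-1}\e^{-s}\e^{-sh^2\Delta}ds$. By (\ref{eq:DBH}) and (\ref{eq:kato}), $\|R\|_{2,\tau}^2\leq Cr_\tau h^{-d}$. As $R^{-1}AR^{-1}$ is uniformly bounded, the first assertion follows.

Let now $\chi$ be invariant and compactly supported in $M_0$, with $0\leq\chi\leq 1$. Locally $M_0$ is a product $K/K_x\times\Rbb^d$. So $\chi A$ acts on $\Hcal_\tau$ as a semi-classical operator on the bundle $\Ecal_\tau\to B$, with principal symbol $\chi\sigma_\tau$. The second assertion therefore holds for $\chi A$. Applying this to $\e^{-h^2\Delta_0}$ and subtracting from (\ref{eq:DBH}), we find that $(4\pi t)^{d/2}\Tr_1((1-\chi)\e^{-t\Delta_0})$ tends to $\int_B(1-\chi)$. Together with (\ref{eq:kato}), this gives
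$$
\limsup_{h\to 0}\ h^d\|(1-\chi)A\|_{1,\tau}\leq C\limsup_{h\to 0}\ h^d\|(1-\chi)R\|_{2,\tau}\|R\|_{2,\tau}\leq Cr_\tau\Big(\int_B(1-\chi)\Big)^{1/2}.
$$
We conclude by letting $\chi$ increase to $1$.
\end{proof}

In particular, a positive invariant elliptic operator of order one has at most $Cr_\tau\lambda^d$ eigenvalues on $\Hcal_\tau$ below $\lambda$, for all $\lambda\geq 1$.

\subsection{Reduction to elliptic operators}

\begin{lem}\label{lem:elliptic}
It is enough to prove Theorem \ref{theo:weyl}, and the existence of $b_\tau$ in Theorem \ref{theo:second}, when $P$ is positive and elliptic of order one, with (b) holding for all $\lambda\geq 1$.
\end{lem}

\begin{proof}
Choose an invariant self-adjoint operator $R$ of order $m$, with scalar principal symbol and with microsupport disjoint from $\T^*_KM$, such that $P'=P+R$ is elliptic and positive. For every $N$ we can write $R=R_N\Omega^N$ modulo a smoothing operator, with $R_N$ of order $m-2N$. Hence
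$$
\|R\,(1+\Delta)^{N-m/2}\|\leq C_N\jt^{2N}\quad\hbox{on }\Hcal_\tau .
$$
So $P$ is a bounded perturbation of $P'$ on $\Hcal_\tau$. It is thus self-adjoint and bounded below there, with discrete spectrum.

Let $\Pi$ be the spectral projection of $\Delta$ for $[0,\Lambda^2]$, with $\Lambda=\jt^{1+\eps/d}$. Taking $N$ large, we get $\|R(1-\Pi)\|\leq C$ on $\Hcal_\tau$. So $R$ is the sum of a self-adjoint operator of norm at most $C$ and of one of rank at most
$$
2\,\mathrm{rank}\,\Pi\leq Cr_\tau\jt^{d+\eps}\leq Cr_\tau\jt^{1+\eps}\lambda^{d-1}\qquad(\lambda\geq\jt).
$$
Since $m\geq 1$, changing $\lambda^m$ by $C$ changes $\lambda$ by $O(1)$. By the min-max principle, Theorem \ref{theo:weyl} for $P'$ implies it for $P$.

For fixed $\tau$, we can take $\Lambda$ so large that $\|R(1-\Pi)\|$ is as small as we like. The rank is then a constant, which is $o(\lambda^{d-1})$ if $d\geq 2$. So a two-term law for $P'$ implies the same law for $P$.

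Finally we replace $P'$ by $P'^{1/m}$. These operations change neither $a_\tau$ nor the bicharacteristic curves in $\T^*_KM$.
\end{proof}

\section{The trace expansion}

In this section we prove the following theorem.

\begin{theo}\label{theo:trace}
Let $A\in\Psi$. There are numbers $c_j(A,\tau)$, linear in $A$, such that for all $J\geq 0$, $\eps>0$, $\tau\in\hat K$ and $h\in(0,1]$,
$$
\Big|h^d\Tr_\tau A-\sum_{j<J}c_j(A,\tau)h^j\Big|\leq C\,r_\tau\,\big(h\jt^{1+\eps}\big)^J,
\qquad |c_J(A,\tau)|\leq C\,r_\tau\,\jt^{J(1+\eps)}.
$$
Here $C$ is a continuous seminorm of $A$, depending on $J$ and $\eps$.
\end{theo}

The coefficient $c_0(A,\tau)$ is given by Proposition \ref{prop:bound}.

\subsection{Sums over lattice points}

Let $\Lambda$ be a finitely generated abelian group and let $\alpha:\Zbb^q\to\Lambda$ be a homomorphism. Identify $\Lambda/\mathrm{torsion}$ with some $\Zbb^s$. For $\nu\in\Lambda$, let $|\nu|$ be the $\ell^1$-norm of its image in $\Zbb^s$, and let $\jn=1+|\nu|$.

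\begin{lem}\label{lem:cones}
The set $\{k\in\Nbb^q\ |\ \alpha(k)=\nu\}$ is a disjoint union of at most $C\jn^q$ sets of the form
$$
v+\Nbb w_1+\cdots+\Nbb w_e .
$$
Here $|v|\leq C\jn$, and the $w_i$ are linearly independent and belong to a finite subset of $\Nbb^q$ which does not depend on $\nu$.
\end{lem}

\begin{proof}
Let $\bar\alpha:\Rbb^q\to\Rbb^s$ be the linear map induced by $\alpha$. Subdivide $\Rbb_+^q$ into a fan of rational simplicial cones, each of which is mapped by $\bar\alpha$ into one closed orthant. The relative interiors of these cones partition $\Nbb^q$.

Fix one cone. Choose integral generators $w_i$ of its edges lying in $\ker\bar\alpha$, and $u_j$ of its other edges. Replacing the $w_i$ by multiples, we may suppose that $\alpha(w_i)=0$. The lattice points of the relative interior are written uniquely as
$$
v_0+\sum_jl_ju_j+\sum_ik_iw_i,\qquad l_j,k_i\in\Nbb,
$$
with $v_0$ in a finite set. The condition $\alpha(k)=\nu$ bears only on $v=v_0+\sum l_ju_j$. The $\bar\alpha(u_j)$ are non-zero integral vectors of one orthant, so $|\alpha(\sum l_ju_j)|\geq\sum l_j$. Hence $\sum l_j\leq C\jn$, which bounds both $|v|$ and the number of choices.
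\end{proof}

\begin{lem}\label{lem:sum}
Let $b$ be a Schwartz function on $\Rbb^r\times\Rbb^q$, and let $n\geq q$. For $\nu=(\nu',\nu'')\in\Zbb^r\times\Lambda$, there are numbers $q_j(\nu)=O(\jn^{j+n})$ such that, for every $J$,
$$
\sum_{k\in\Nbb^q,\ \alpha(k)=\nu''}b(h\nu',hk)=\sum_{j<J}q_j(\nu)h^{j-n}+O\big(h^{J-n}\jn^{J+n}\big).
$$
The constants are continuous seminorms of $b$.
\end{lem}

\begin{proof}
Suppose first that $h\jn\leq 1$. One of the sets of Lemma \ref{lem:cones} contributes
$$
\sum_{k\in\Nbb^e}b\Big(h\nu',\,hv+h\sum_ik_iw_i\Big),\qquad e\leq n .
$$
Apply Taylor's formula at order $J$ in the variable $(h\nu',hv)$, which is $O(h\jn)$. The remainder contributes $O((h\jn)^Jh^{-e})$. A term of degree $i<J$ is $h^i$, times a monomial of degree $i$ in $(\nu',v)$, times a sum $\sum_{k\in\Nbb^e}g(hk)$. Here $g$ is a Schwartz function which does not depend on $v$ or $\nu$. By the Euler--Maclaurin formula in each variable, this last sum has an asymptotic expansion in the powers $h^{j-e}$, $j\geq 0$. So the contribution of our set has the required form, with coefficients $O(\jn^j)$ and remainder $O(h^{J-n}\jn^J)$. There are $O(\jn^n)$ sets.

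If $h\jn\geq 1$, the left hand side is $O(h^{-n})$, and every term is bounded by the remainder.
\end{proof}

\subsection{The case of a torus}

Let $T$ be a torus in $K$. For a weight $\nu$ of $T$, let $\Tr^T_\nu$ be the trace on the $\nu$-weight space of $L^2(M,\Ecal)$.

\begin{prop}\label{prop:torus}
Let $A\in\Psi$. There are numbers $q_j(\nu)$ such that, for every $J$,
$$
\Tr^T_\nu A=\sum_{j<J}q_j(\nu)h^{j-n}+O\big(h^{J-n}\jn^{J+n}\big).
$$
The constant is a continuous seminorm of $A$.
\end{prop}

\begin{proof}
We use only the $T$-invariance of $A$. If $\sum\chi_i^2=1$ with $T$-invariant functions $\chi_i$, then $\Tr^T_\nu A=\sum\Tr^T_\nu(\chi_iA\chi_i)$. So we may suppose that $A$ is supported in a tube $T\times_SW$. Here $S$ is the stabilizer of a point $x$, and $W$ is a Euclidean representation of $S$, of dimension $q$. Over the tube, $\Ecal=T\times_S(W\times\Ecal_x)$, and we may use the product measure. Changing $A$ by a negligible operator, we may also suppose that its kernel is supported near the diagonal.

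Choose a subtorus $T'$ whose Lie algebra is a complement to that of $S$. Then $T'\times W$ is a finite covering of the tube, and $A$ lifts to an operator on $L^2(T'\times W)\otimes\Ecal_x$ which commutes with $T'\times S$. Let $\nu'$ and $\nu''$ be the restrictions of $\nu$ to $T'$ and $S$. The $\nu$-weight space of the tube is the $(\nu',\nu'')$-weight space of the covering. On the $\nu'$-weight space of $T'$, the lifted operator is the Weyl quantization on $L^2(W)\otimes\Ecal_x$ of a symbol $a(h\nu',\,\cdot\,;h)$. Here $a(\zeta,z;h)$ is Schwartz in $(\zeta,z)\in(\mathfrak{t}')^*\times\T^*W$, with an expansion in powers of $h$.

The group $S$ is abelian, so $\T^*W=W\otimes\Cbb$ has an orthonormal basis of eigenvectors of $S$. Let $z_1,\ldots,z_q$ be the corresponding complex coordinates, and let $I_i=|z_i|^2/2$. The associated creation operators produce an orthonormal basis $(e_k)_{k\in\Nbb^q}$ of Hermite functions of $L^2(W)$. The number operators $\hat I_i=\Op(I_i)-h/2$ satisfy $\hat I_ie_k=hk_ie_k$. The group $S$ acts on $e_k$ by a character $\alpha(k)$, and $\alpha:\Zbb^q\to\hat S$ is a homomorphism.

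We decompose $\Ecal_x$ into characters of $S$. The trace is then a finite sum of expressions
\begin{equation}\label{eq:diagonal}
\sum_{k\in\Nbb^q,\ \alpha(k)=\nu''-\gamma}\big\langle\Op(a(h\nu',\,\cdot\,;h))\,e_k,e_k\big\rangle ,
\end{equation}
with $\gamma\in\hat S$ fixed and $a$ scalar.

The $\hat I_i$ generate the action of $U(1)^q$ on the coordinates $z_i$, and the Weyl calculus is exactly covariant for this action. So the diagonal entries do not change if we average $a$ over $U(1)^q$. By Whitney's theorem on even functions, the leading term of the averaged symbol is $b_0(\zeta,I_1,\ldots,I_q)$, with $b_0$ Schwartz. The operator $b_0(\zeta,\hat I_1,\ldots,\hat I_q)$ is pseudo-differential, with principal symbol $b_0(\zeta,I)$ and with $U(1)^q$-invariant full symbol \cite{Charbonnel,DS}. We subtract it and iterate. For every $J$, the averaged operator equals
$$
\sum_{j<J}h^jb_j(\zeta,\hat I_1,\ldots,\hat I_q)
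$$
up to a remainder of trace norm $O(h^{J-q})$, uniformly in $\zeta$. The $b_j$ can be chosen to depend linearly and continuously on $a$. Thus (\ref{eq:diagonal}) equals
$$
\sum_{j<J}h^j\sum_{\alpha(k)=\nu''-\gamma}b_j(h\nu',hk)+O(h^{J-n}),
$$
and Lemma \ref{lem:sum} applies, with $\Lambda=\hat S$.
\end{proof}

\subsection{The general case}

We now prove Theorem \ref{theo:trace}.

\medskip

\begin{proof}
Suppose first that $K$ is connected, with maximal torus $T$. Let $\nu_\tau$ be the highest weight of $\tau$. By the Weyl character formula,
$$
\Tr_\tau A=\sum_w\operatorname{sign}(w)\,\Tr^T_{\nu_\tau+\rho-w\rho}A ,
$$
the sum being over the Weyl group. So $\Tr_\tau A$ has an expansion as in Proposition \ref{prop:torus}. By Proposition \ref{prop:bound}, the coefficients of the powers $h^{j-n}$ with $j<n-d$ vanish. After renumbering we obtain, for every $J'$,
$$
\Big|h^d\Tr_\tau A-\sum_{j<J'}c_jh^j\Big|\leq Ch^{J'}\jt^{J'+2n}.
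$$
Put $\eta=h\jt^{1+\eps}$, and choose $J'>J$ with $J'\eps\geq 2n$. The right hand side is then at most $C\eta^{J'}$. Using Proposition \ref{prop:bound} again, we see that $\sum_{j<J'}c_jh^j$ is bounded by $Cr_\tau$ for $0<\eta\leq 1$. This sum is a polynomial in $\eta$ of degree less than $J'$, so its coefficients are also bounded by $Cr_\tau$. That is,
$$
|c_j|\leq Cr_\tau\jt^{j(1+\eps)},\qquad j<J'.
$$
Dropping the terms with $J\leq j<J'$ proves the theorem for $\eta\leq 1$. For $\eta\geq 1$, each term on the left of the stated inequality is $O(r_\tau\eta^J)$.

If $K$ is not connected, embed it in a unitary group $U$. Consider the manifold $M'=U\times_KM$ and the bundle $U\times_K(\Ecal\otimes V_\tau^*)$. Let $\Delta_U$ be a bi-invariant Laplacian on $U$. The operator $\e^{-h^2\Delta_U}\otimes A$ on $U\times M$ commutes with the free action of $K$. It therefore descends to a $U$-invariant operator of class $\Psi$ on $M'$. The $U$-invariant sections on $M'$ form the space $\Hcal_\tau$, and the descended operator acts on them as $A$. Since $M'/U=M/K$, the connected case applies.
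\end{proof}

\section{The Weyl law}

In this section $P$ is positive and elliptic of order one, as Lemma \ref{lem:elliptic} allows. Its symbol $p$ is an arbitrary positive definite matrix. We set $h=1/\lambda$.

\subsection{A propagation estimate}

Let $F\in\Psi_0$ be self-adjoint, with scalar principal symbol. Then $G=i[P,F]$ belongs to $\Psi_0$. Let $X$ be $hP$, or an element of $\Psi_0+\Rbb$. The iterated commutators $X_k=[\cdots[X,F],\ldots,F]$ belong to $h^k\Psi_0$ for $k\geq 1$. Fourier inversion and Taylor's formula give
\begin{equation}\label{eq:commutator}
[X,g(F)]=\sum_{k=1}^{N-1}\frac{(-1)^{k-1}}{k!}X_k\,g^{(k)}(F)+O\big(h^N\|\widehat{g^{(N)}}\|_{L^1}\big).
\end{equation}
The same formula holds without the signs when the $g^{(k)}(F)$ are placed on the left. We apply it to functions $g$ varying on a scale $L\geq h^{1-\delta}$, up to logarithms. The remainder is then smaller than any given power of $h$ when $N$ is large. This has two consequences:
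\begin{itemize}
\item $Xg(F)X'$ is negligible if $X,X'\in\Psi_0+\Rbb$ have disjoint microsupports;
\item $1_{I}(F)\,X\,1_{I'}(F)$ is negligible if $X\in\Psi_0$ and the intervals $I,I'$ are at distance at least $cL$.
\end{itemize}

\begin{lem}\label{lem:speed}
Let $G_1\in\Psi_0+\Rbb$ be self-adjoint, with $G_1\geq v$ for some $v\in\Rbb$. Fix $\delta,\kappa>0$, and let $h^{1-\delta}\leq L\leq 1$. Let $\|u\|\leq 1$ and $u_t=\e^{-itP}u$. Assume either that $G_1=G$, or that $u_t-A'u_t$ is negligible for $0\leq t\leq L$, where the microsupport of $A'\in\Psi_0$ is disjoint from that of $G-G_1$.

If $1_{(-\infty,a]}(F)u$ is negligible, then $1_{(-\infty,\,a+vt-\kappa L]}(F)u_t$ is negligible for $0\leq t\leq L$. The estimates are uniform in $a$, $L$ and $u$.
\end{lem}

\begin{proof}
Choose a smooth function $w$ equal to $0$ on $(-\infty,-\kappa]$ and to $1$ on $[0,\infty)$, with $w'=\omega^2$ for some smooth $\omega$. Fix $N$ and put $\ell=N|\log h|$. Consider the weight
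$$
\Gamma_t(y)=\exp\Big(-\ell\,w\Big(\frac{y-a-vt}{L}\Big)\Big).
$$
It satisfies $|\Gamma_t^{(k)}|\leq C(\ell/L)^k\,\Gamma_t$. Let $\phi_t=\Gamma_t(F)u_t$. By hypothesis $\|\phi_0\|=O(h^N)$. By (\ref{eq:commutator}),
$$
\frac{d\phi_t}{dt}=-iP\phi_t+(G-v)\,\Gamma_t'(F)u_t+O\Big(\frac{h\ell^2}{L^2}\Big)\|\phi_t\|+O(h^\infty).
$$
The assumption on $u_t$ allows us to replace $G$ by $G_1$, with a negligible error. Write $\omega_t=\omega((F-a-vt)/L)$. Then $\Gamma'_t(F)u_t=-\frac{\ell}{L}\,\omega_t^2\phi_t$. Since $[G_1,\omega_t]=O(h/L)$, we have
$$
\operatorname{Re}\langle(G_1-v)\omega_t^2\phi_t,\phi_t\rangle\geq\langle(G_1-v)\omega_t\phi_t,\omega_t\phi_t\rangle-\frac{Ch}{L}\|\phi_t\|^2\geq-\frac{Ch}{L}\|\phi_t\|^2 .
$$
Hence
$$
\frac{d}{dt}\|\phi_t\|^2\leq\frac{Ch\ell^2}{L^2}\|\phi_t\|^2+O(h^\infty).
$$
As $h\ell^2/L$ tends to $0$, Gronwall's lemma gives $\|\phi_t\|=O(h^N)$ for $0\leq t\leq L$. Finally, $\Gamma_t=1$ on $(-\infty,a+vt-\kappa L]$, and $N$ is arbitrary.
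\end{proof}

\subsection{The wave trace for small time}

\begin{prop}\label{prop:wave}
Let $Z$ be a compact subset of $\T^*M\setminus 0$. There is $T_0>0$ with the following property. For every $A\in\Psi_0$ with microsupport in $Z$, and every $\delta>0$, the trace $\Tr_\tau(\e^{-itP}A)$ is negligible, uniformly for
$$
h^{1-\delta}\leq|t|\leq T_0,\qquad \jt\leq h^{-1+\delta}.
$$
\end{prop}

\begin{proof}
Taking adjoints, we may suppose $t>0$. By Lemma \ref{lem:conormal} and a partition of unity, we may suppose that $Z$ is a small invariant neighborhood of the orbit of a point $(x_0,\xi_0)\in\T^*_KM$, with $\xi_0\neq 0$.

{\em The escape function.} Near $K\cdot x_0$, let $Y$ be the gradient of half the squared distance to this orbit. It is an invariant vector field. It vanishes at $x_0$, where its differential is the orthogonal projection onto the normal space to the orbit. Let $F\in\Psi_0$ be self-adjoint, with scalar principal symbol, and microlocally equal near $K\cdot(x_0,\xi_0)$ to the symmetric part of $-ih\nabla_Y$.

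Since $Y(x_0)=0$, the principal symbol of $G=i[P,F]$ at $(x_0,\xi_0)$ is the derivative of $p(x_0,\cdot)$ in the direction ${}^t(dY)\xi_0$. Now ${}^t(dY)\xi_0=\xi_0$, because $\xi_0$ is conormal to the orbit. By Euler's identity, this symbol is $p(x_0,\xi_0)$, which is positive definite. So there are $v>0$ and an invariant neighborhood of $K\cdot(x_0,\xi_0)$ on which the symbol of $G$ is at least $2v$. By G\aa rding's inequality, there is $G_1\in\Psi_0+\Rbb$ which agrees microlocally with $G$ on a smaller invariant neighborhood $U$, and satisfies $G_1\geq v$ for small $h$. We take $Z\subset U$.

{\em Finite speed.} Let $F_0\in\Psi_0$ be self-adjoint, with scalar principal symbol and microsupport in $U$, and microlocally equal to $1$ near $Z$. Let $u=Au'$ with $u'$ bounded. Then $1_{(-\infty,3/4]}(F_0)u$ is negligible. Apply Lemma \ref{lem:speed} to $F_0$, with $L=T_0$, with $i[P,F_0]$ in the role of both $G$ and $G_1$, and with any lower bound of this operator in the role of $v$. If $T_0$ is small, we find that $1_{(-\infty,1/2]}(F_0)u_t$ is negligible for $0\leq t\leq T_0$. So $u_t-A'u_t$ is negligible, where $A'=\theta(F_0)$ and $\theta$ is a cutoff which vanishes near $0$ and equals $1$ on $[1/2,\infty)$. The microsupport of $A'$ lies in $U$. The assumption of Lemma \ref{lem:speed} thus holds for $F$ and $G_1$.

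{\em The trace.} Fix $t$. Choose a partition of unity $\sum_k\chi_k^2=1$ on the spectrum of $F$, with $O(1/t)$ terms and with $\chi_k$ supported in $[y_k,y_k+vt/8]$. Then
$$
\Tr_\tau(\e^{-itP}A)=\sum_k\Tr_\tau E_k,\qquad E_k=\chi_k(F)\e^{-itP}A\,\chi_k(F).
$$
Let $u=A\chi_k(F)u'$ and $a=y_k-vt/8$. By (\ref{eq:commutator}), $1_{(-\infty,a]}(F)u$ is negligible. Lemma \ref{lem:speed}, with $L=t$ and $\kappa=v/4$, shows that $1_{(-\infty,\,y_k+5vt/8]}(F)u_t$ is negligible. Hence $\|E_k\|$ is negligible.

Up to an error which is negligible in trace norm, $A$ has rank $O(h^{-n})$: compose it with a spectral projection of $h^2\Delta$ on a large fixed interval. The same then holds for $E_k$. So $E_k$ is negligible in trace norm, and we can sum over $k$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:weyl}}\label{subsec:proof}

Fix $\eps>0$. If $\jt^{1+\eps}\geq\lambda$, the estimate follows from the bound $N_\tau(\lambda)\leq Cr_\tau\lambda^d$. So we assume $\jt^{1+\eps}\leq\lambda$. Then
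$$
\eta:=h\jt^{1+\eps/2}\leq h^{\eps_1},\qquad \eps_1=\frac{\eps}{2+2\eps}.
$$

Choose $\phi\in C_c^\infty(0,\infty)$ with $\phi\geq 0$, and $\psi\in C_c^\infty(-\infty,1)$, such that $\phi+\psi=1$ on $[0,1]$ and $\psi=1$ near $0$. Let $R\geq 0$ be an invariant classical operator of order zero. We need only $R=1$ here, and the general case serves in the next subsection. Let $(u_i)$ be an orthonormal basis of $\Hcal_\tau$ with $Pu_i=\lambda_iu_i$. Consider the positive measure on $\Rbb$
$$
\mu^R=\frac{h^d}{r_\tau}\sum_i\phi(h\lambda_i)\,\langle Ru_i,u_i\rangle\,\delta_{h\lambda_i}.
$$
We have
\begin{equation}\label{eq:split}
h^dN_\tau(\lambda)=h^d\Tr_\tau\psi(hP)+r_\tau\,\mu^1\big((-\infty,1]\big).
\end{equation}
The first term is covered by Theorem \ref{theo:trace}, so we study the second.

By Theorem \ref{theo:trace}, the map $f\mapsto c_j(Rf(hP),\tau)$ is a distribution on $(0,\infty)$. Replacing $f(E)$ by $f(aE)$ has the same effect on $f(hP)$ as replacing $h$ by $ah$. So this distribution is homogeneous:
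$$
c_j(Rf(hP),\tau)=r_\tau\,\gamma_j(R)\int_0^\infty f(E)E^{d-1-j}dE,\qquad h^j|\gamma_j(R)|\leq C\eta^j .
$$
Fix $J$ with $J\eps_1\geq 4$, and define
$$
\nu^R=\sum_{j<J}h^j\gamma_j(R)\,\phi(E)E^{d-1-j}dE .
$$

\begin{lem}\label{lem:tauber}
Let $T_0$ be given by Proposition \ref{prop:wave}, with $Z$ the microsupport of $\phi(hP)$. Let $T=T_0$, or let $T>T_0$ be such that $\Tr_\tau(\e^{-itP}R\phi(hP))$ is negligible for $T_0\leq|t|\leq T$. Then
$$
\big|\mu^R((-\infty,1])-\nu^R((-\infty,1])\big|\leq\frac{C_0h}{T}\big(\gamma_0(R)+C\eta\big)+Ch^2,
$$
where $C_0$ depends only on $\phi$ and $d$.
\end{lem}

\begin{proof}
The Fourier transform of $\mu^R$ is
$$
\widehat{\mu^R}(s)=\frac{h^d}{r_\tau}\Tr_\tau\big(\e^{-ishP}R\,\phi(hP)\big).
$$
Apply Theorem \ref{theo:trace} to $Rf_s(hP)$, with $f_s(E)=\phi(E)\e^{-isE}$. The seminorms of $f_s$ grow polynomially in $s$. So there is an integer $k\geq 2$ such that
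$$
|\widehat{\mu^R}(s)-\widehat{\nu^R}(s)|\leq C\eta^J(1+|s|)^k\leq Ch^4(1+|s|)^k .
$$
This is $O(h^3)$ for $|s|\leq h^{-1/k}$. For $h^{-1/k}\leq|s|\leq T/h$, both transforms are negligible. For $\mu^R$ this follows from Proposition \ref{prop:wave} and the hypothesis. For $\nu^R$ it holds because its density is bounded in $C_c^\infty$. Thus the difference is $O(h^3)$ on all of $|s|\leq T/h$.

Add to $\nu^R$ a multiple $O(h^3)$ of a fixed smooth density, so that the two total masses agree. The difference of the transforms is now also $O(|s|)$. We use Esseen's inequality \cite[XVI.3]{Feller}: if $\mu$ is a positive measure, and $\nu$ has the same mass and a density bounded by $\mathfrak{m}$, then
$$
\sup_E\big|(\mu-\nu)((-\infty,E])\big|\leq\frac1\pi\int_{-S}^{S}\frac{|\hat\mu(s)-\hat\nu(s)|}{|s|}\,ds+\frac{24\,\mathfrak{m}}{\pi S}.
$$
We take $S=T/h$. The integral is $O(h^3|\log h|)$, and $\mathfrak{m}\leq C_0(\gamma_0(R)+C\eta)$.
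\end{proof}

Take $R=1$ and $T=T_0$. By (\ref{eq:split}), Theorem \ref{theo:trace} and Lemma \ref{lem:tauber},
$$
h^dN_\tau(\lambda)=c_0(\psi(hP),\tau)+r_\tau\gamma_0(1)\int_0^1\phi(E)E^{d-1}dE+O(r_\tau\eta).
$$
Proposition \ref{prop:bound} gives $c_0(f(hP),\tau)=d\,a_\tau\int_0^\infty f(E)E^{d-1}dE$. So the first two terms add up to $a_\tau$. This proves Theorem \ref{theo:weyl}.\hfill$\Box$

\subsection{Existence of the second term}

We now fix $\tau$ and make the hypotheses of Theorem \ref{theo:second}. The argument follows \cite{DG}.

Let $\Sigma=\T^*_KM\cap\{p=1\}$. By Proposition \ref{prop:bound}, $\gamma_0(R)$ is obtained by integrating the symbol of $R$, when it is scalar, against a finite measure on $\Sigma/K$. This measure is the Liouville measure of $\{p=1\}\subset\T^*B$, up to a constant.

Let $T>T_0$. Let $\Sigma_T$ be the set of $z\in\Sigma$ such that $\Phi_t(z)\in K\cdot z$ for some $t$ with $T_0\leq|t|\leq T$. It is closed and invariant, and it has measure zero. So there is an invariant classical operator $R$ of order zero, with scalar principal symbol, such that
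\begin{itemize}
\item $0\leq R\leq 1$ and $\gamma_0(R)\leq 1/T$;
\item $1-R$ is smoothing on a conic neighborhood of $\Sigma_T$.
\end{itemize}
One can take a cutoff function of a self-adjoint operator whose symbol is supported near $\Sigma_T$.

Every orbit in $\Sigma\setminus\Sigma_T$ has an invariant conic neighborhood $U$ with $\Phi_t(U)\cap U=\emptyset$ for $T_0\leq|t|\leq T$. By Egorov's theorem, $\Tr_\tau(\e^{-itP}A)$ is negligible for these $t$ whenever $A\in\Psi_0$ has its microsupport in $U$. By a partition of unity and Lemma \ref{lem:conormal}, the hypothesis of Lemma \ref{lem:tauber} holds for $1-R$ and $T$.

We apply that lemma to $(1-R,T)$ and to $(R,T_0)$, and we add the results:
$$
\limsup_{h\to 0}\ h^{-1}\big|\mu^1((-\infty,1])-\nu^1((-\infty,1])\big|\leq\frac{C_0\gamma_0(1)}{T}+\frac{C_0}{T\,T_0}.
$$
Since $T$ is arbitrary, the left hand side is zero. By (\ref{eq:split}), the two-term law holds, with
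$$
b_\tau=c_1(\psi(hP),\tau)+r_\tau\gamma_1(1)\int_0^1\phi(E)E^{d-2}dE .
$$
The value of $b_\tau$ for Laplace operators is computed in Subsection \ref{subsec:laplace}.

\section{Examples}

\subsection{Heat operators}

We prove Theorem \ref{theo:heat}. Let $P$ be a differential operator of order $m$. Its symbol is positive at both $\xi$ and $-\xi$ for some $\xi$, so $m$ is even. For $C$ large, $Q=P+C\,\Omega^{m/2}$ has a positive definite principal symbol. Hence $\e^{-h^mQ}\in\Psi$. On $\Hcal_\tau$ the operator $Q-P$ is a constant $c$, so
$$
\Tr_\tau\e^{-tP}=\e^{ct}\Tr_\tau\e^{-tQ}.
$$
Theorem \ref{theo:trace}, with $h=t^{1/m}$, gives the expansion.\hfill$\Box$

\medskip

Let $D$ be a transversally elliptic differential operator of positive order, and let $\alpha_j^+(\tau)$ and $\alpha_j^-(\tau)$ be the heat coefficients of $D^*D$ and $DD^*$. The non-zero eigenvalues of these two operators agree. So $\alpha^+_j=\alpha^-_j$ for $j\neq d$, and $\alpha^+_d(\tau)-\alpha^-_d(\tau)$ is the multiplicity of $\tau$ in the index of $D$. It is the Fourier coefficient of the generalized function computed in \cite{BV,PV}.

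\subsection{Laplace operators}\label{subsec:laplace}

Let $P$ be a differential operator with $p=|\xi|^2$, and fix $\tau$. For an invariant function $\chi$, write $c_1(\chi)=c_1(\chi\e^{-h^2P},\tau)$.

\begin{prop}\label{prop:c1}
We have
$\displaystyle c_1(\chi)=-\frac12\,(4\pi)^{(1-d)/2}\int_{\partial B}\chi\,\beta_\tau\,d\!\vol$.
\end{prop}

When the two-term law holds, a Laplace transform gives $c_1(1)=\Gamma(\frac{d+1}{2})\,b_\tau$. Since $\omega_{d-1}=\pi^{(d-1)/2}/\Gamma(\frac{d+1}{2})$, this proposition completes the proof of Theorem \ref{theo:second}.

\medskip

\begin{proof}
Let $x\in M$ have stabilizer $S$ and slice $W=W^S\oplus W'$. The stratum of $x$ in $M/K$ has dimension $e=\dim W^S$. The points of the slice outside $W^S$ lie in strata of larger dimension. Near $x$, the boundary $\partial B$ is bi-Lipschitz to the product of $W^S$ with a cone. By induction on $d$, its volume in a ball of radius $r$ is $O(r^{d-1})$. As $\beta_\tau$ is bounded, the right hand side of the formula makes sense.

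Let $u(\chi)$ be the difference between the two sides. We show by descending induction on $e$ that $u$ vanishes near each stratum. On the principal stratum, $P$ induces an operator of Laplace type on $\Ecal_\tau\to B$. Its odd heat coefficients vanish, so $u=0$ there. Let now $e<d$.

{\em Rescaling.} An element of $\Hcal_\tau$ supported near $K\cdot x$ is the same as an $S$-invariant function $W\to\Ecal_x\otimes V_\tau^*$. On such functions, derivatives along a complement of $\mathfrak{s}$ in $\mathfrak{k}$ act as operators of order zero. So $P$ acts as an $S$-invariant operator $P_W$ of Laplace type on $W$. We can take $P_W$ symmetric, since replacing it by its symmetric part does not change its action on invariants. By locality of the heat kernel, $c_1$ can be computed from $P_W$, extended in any invariant way to the sphere $W\cup\{\infty\}$.

Let $z\in W^S$ be near $0$. Let $\chi$ range over a bounded family of invariant test functions on $W$, and let $\chi_{z,r}(w)=\chi((w-z)/r)$. Dilate by $1/r$ around $z$. As $r\to 0$, the dilated operator $r^2P_W$ converges in $C^\infty$ to the constant coefficient Laplacian of the metric at $z$. Let $c_1^{z}$ be the coefficient attached to this flat operator. The coefficients in Theorem \ref{theo:trace} depend continuously on the operator, so
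\begin{equation}\label{eq:scaling}
c_1(\chi_{z,r})=r^{d-1}\big(c^z_1(\chi)+o(1)\big),
\end{equation}
uniformly in $z$ and $\chi$. In particular $u(\chi_{z,r})=O(r^{d-1})$.

{\em The flat model for $e=d-1$.} Here $W'=\Rbb^{k+1}$, and $S$ is transitive on its unit sphere. Decompose the equivariant functions on this sphere into spherical harmonics. The flat Laplacian becomes a sum of $r_\tau$ operators. Each is the sum of the Laplacian of $\Rbb^{d-1}$ and of a radial Bessel operator of order $\beta=l+\frac{k-1}{2}$, and these orders add up to $\beta_\tau(x)$. The heat kernel of the Bessel operator on the diagonal is $\frac{\rho}{2t}\e^{-\rho^2/2t}I_\beta(\rho^2/2t)\,d\rho$. For an even Schwartz function $g$,
$$
\int_0^\infty g(\rho)\,\frac{\rho}{2t}\e^{-\rho^2/2t}I_\beta\Big(\frac{\rho^2}{2t}\Big)d\rho=\frac{1}{\sqrt{4\pi t}}\int_0^\infty g\,d\rho-\frac{\beta}{2}\,g(0)+O(\sqrt t).
$$
For $g=\e^{-\rho^2}$, this follows from $\int_0^\infty\e^{-sy}I_\beta(y)dy=(s-\sqrt{s^2-1})^\beta/\sqrt{s^2-1}$. When $g(0)=0$, it follows from $\sqrt{2\pi y}\,\e^{-y}I_\beta(y)=1+O(1/y)$. So the proposition holds for the flat operator. By (\ref{eq:scaling}), $u(\chi_{z,r})=o(r^{d-1})$ when $e=d-1$.

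{\em Conclusion.} In both cases we have $u(\chi_{z,r})=o(r^e)$. Let $\chi$ be supported near $x$. By the induction hypothesis, $u(\chi)$ does not change if we multiply $\chi$ by a cutoff to the $r$-neighborhood of $W^S$. A partition of unity of mesh $r$ on $W^S$ splits the product into $O(r^{-e})$ functions of the form $\chi'_{z,r}$, with $\chi'$ in a bounded family. Hence $u(\chi)=o(1)$ as $r\to 0$, that is, $u(\chi)=0$.
\end{proof}

\subsection{Riemannian foliations}

Consider a Riemannian foliation of codimension $q$ on a closed connected manifold, with a bundle-like metric. Let $d\geq 1$ be the dimension of the space of leaf closures. Richardson \cite{Richardson01,Richardson10} identifies the spectrum of the basic Laplacian on functions with the invariant spectrum of the Laplacian of a closed Riemannian $O(q)$-manifold, whose orbit space is the space of leaf closures.

Theorems \ref{theo:weyl} and \ref{theo:heat} therefore apply. The number of basic eigenvalues below $\lambda^2$ is $a\lambda^d+O(\lambda^{d-1})$, and the basic heat trace has an asymptotic expansion in the powers $t^{(j-d)/2}$ alone. The logarithmic terms allowed for in \cite{Richardson10} are all zero.

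\end{document}
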